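\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\subjclass[2020]{35Q53, 35Q55, 37K15}
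\keywords{Modified Benjamin--Ono equation, Global well-posedness, Box decomposition, Linearized NLS}

\title[Defocusing mBO below the energy space]{Global well-posedness of the defocusing modified Benjamin--Ono equation below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing modified Benjamin--Ono equation is globally well-posed in $H^s(\R)$ for $s>s_0$, with some $s_0<1/2$ and for data of any size. This goes below the $H^{1/2}$ result of Kenig and Takaoka \cite{KT}, where even local well-posedness was open. The proof decouples the equation into cubic Schr\"odinger equations indexed by frequency boxes. These are controlled by a dispersive estimate for the linearized defocusing cubic NLS, whose constant is polynomial in the mass of the background solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the defocusing modified Benjamin--Ono (mBO) equation
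\begin{equation}\label{mbo}
\begin{cases}
\partial_tu+\mathcal H\partial_x^2u+\partial_x(u^3)=0,\quad (t,x)\in\R^2,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $\mathcal H$ is the Hilbert transform, so that $\mathcal H\partial_x=|D|$. This is the cubic counterpart of the Benjamin--Ono model for internal waves. It conserves the $L^2$ norm and the energy
\[
E(u)=\int \tfrac12u|D|u+\tfrac14u^4\,dx,
\]
but it is not known to be integrable. If $u$ is a solution, then so is
\begin{equation}\label{scaling}
u^\lambda(t,x)=\lambda^{-1/2}u(t/\lambda^2,x/\lambda),\qquad\lambda>0.
\end{equation}
Thus $L^2$ is the critical space, while $H^{1/2}$ is the energy space.

Local well-posedness in $H^s(\R)$ was proved by Kenig and Koenig \cite{KK} for $s\ge1$ and by Molinet and Ribaud \cite{MR} for $s>1/2$. Kenig and Takaoka \cite{KT} reached $s=1/2$ and deduced global well-posedness of \eqref{mbo} for all $s\geq1/2$. For $s<1/2$ the solution map is not $C^3$ (see \cite{KT,Sch}), so iteration cannot go further. Guo \cite{Guo}, who treats the two signs of the nonlinearity alike, proved local-in-time a priori bounds for $s>1/4$. He conjectured that the solution map extends continuously to $H^s$ in that range. Schippa \cite{Sch} obtained the analogous bounds on the circle. These arguments do not control differences of solutions, and the recent paper \cite{By} lists well-posedness as open for every $0\le s<1/2$. For the family with stronger dispersion, global well-posedness was recently proved down to the threshold for iteration \cite{BCS}.

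For the cubic NLS and mKdV equations on the line, the corresponding threshold was crossed in \cite{HKV} by the method of commuting flows, which needs the equation itself to be integrable. For non-integrable cubic Schr\"odinger models, global a priori bounds below the threshold were obtained in \cite{IMT}, where well-posedness at that regularity is left open.

We prove that $H^{1/2}$ is not the threshold for well-posedness of \eqref{mbo}.

\begin{thm}\label{th1}
There is $s_0<1/2$ such that \eqref{mbo} is globally well-posed in $H^s(\R)$ for $s_0<s<1/2$. More precisely, for every $T>0$ the solution map on $H^\infty$ has a unique continuous extension $H^s\to C([-T,T];H^s)$, whose values solve \eqref{mbo} in the sense of distributions. If $\|u_0\|_{H^s},\|v_0\|_{H^s}\le A$, then the corresponding solutions satisfy
\begin{equation}\label{mainest}
\|u(t)\|_{H^s}\le C_{s,A}\langle t\rangle^{5(1/2-s)},\qquad
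\sup_{|t|\le T}\|u(t)-v(t)\|_{L^2}\le C_{s,A,T}\|u_0-v_0\|_{H^{1/4}}.
\end{equation}
\end{thm}

\begin{rem}
Theorem \ref{th1} proves Guo's conjecture, globally in time, for the defocusing sign and $s>s_0$. It does not reach the full range $s>1/4$: the number $1/2-s_0$ given by the proof is very small, and we have not optimized it. The focusing equation is not covered. As in the conjecture, solutions are unique as limits of smooth solutions.
\end{rem}

Our starting point is the work of Chen, Guo and Huang \cite{CGH} on mKdV, which develops an earlier idea of Guo and Huang. They cut the frequency line into boxes and combine bilinear Strichartz estimates with the almost orthogonality of the boxes. In their trilinear estimate, only the interaction of a box with itself requires the sharp regularity. Every other term has a power of the frequency to spare. We use this principle below the threshold, where the self-interaction can no longer be treated as a perturbation.

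For \eqref{mbo}, the self-interaction of a box at frequency $N$ is described by the defocusing cubic NLS (compare \cite{CCT} for mKdV). We write this equation and its linearization as
\begin{align}
i\partial_tq+\partial_x^2q&=2|q|^2q,\label{nls}\\
i\partial_th+\partial_x^2h&=4|q|^2h+2q^2\bar h.\label{lnls}
\end{align}
The mass $M$ of $q$ can be as large as $N^{1-2s}$. Gronwall's inequality then allows $h$ to grow by a factor $\exp(M^C)$, which no power of $N$ can compensate. The new ingredient is that the growth is only polynomial.

\begin{thm}\label{th2}
There is an absolute constant $C$ with the following property. Let $q$ be a Schwartz solution of \eqref{nls} with $\|q(0)\|_{L^2}^2\le M$, where $M\ge2$. Then Schwartz solutions of \eqref{lnls} satisfy, for $0<t\le1$,
\[
\|h(t)\|_{L^\infty}\le M^Ct^{-1/2}\|h(0)\|_{L^1},\qquad \|h(t)\|_{L^2}\le M^C\|h(0)\|_{L^2}.
\]
\end{thm}

To prove this, we write the kernel of \eqref{lnls} using Kaup's closure relation for squared eigenfunctions \cite{Kaup}. We then move the contour to the nodal line of a harmonic function, and cross the real axis by means of Beurling's estimate. Two further tools in the proof of Theorem \ref{th1} are borrowed. Low frequencies are removed by a version of the gauge transform of \cite{TaoBO,MR,KT}, and the global bound follows the almost conservation method of \cite{CKSTT}.

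\section{Preliminary}

Throughout, $\e=1/2-s\in(0,10^{-6}]$ and $b=1/2-\e$. A constant $C$ in an exponent is always absolute, and in particular independent of $\e$. Constants implicit in $\les$ may depend on $\e$. The letters $N,N_j$ denote dyadic integers. A \emph{smooth solution} is a real solution in $C_tH^\infty$. By \cite{KT}, such solutions exist globally for all real $H^\infty$ data and depend continuously on the data in each $H^k$, $k\geq1$.

Fix an even $\varphi\in C_c^\infty((-2,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Put $P_{\le K}=\varphi(D/K)$, $P_{>K}=1-P_{\le K}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. For a set $J\subset\R$, let $\Box_J=1_J(D)$. The \emph{spectrum} of a function is the support of its spatial Fourier transform.

Let $\omega(\xi)=\xi|\xi|$, $W(t)=e^{-it\omega(D)}$ and $L=\partial_t+\partial_x|D|$. On functions with positive spectrum, $L=\partial_t-i\partial_x^2$. The Bourgain norm
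\[
\|f\|_{X^\beta}=\|\langle\tau+\omega(\xi)\rangle^\beta\widehat f(\tau,\xi)\|_{L^2}
\]
is invariant under translation and complex conjugation. We write $Q_{\ge\lambda}$ for the projection to $|\tau+\omega(\xi)|\ge\lambda$. For an interval $I$ of length at most one, set
\[
\|F\|_{Y(I)}=\|1_IF\|_{X^{-b}},\qquad \|f\|_{X(I)}=\|f\|_{L^\infty_IL^2_x}+\|Lf\|_{Y(I)}.
\]
We omit $I$ when it is fixed. Both norms are subadditive under subdivision of $I$. Restriction to a subinterval is uniformly bounded, because $b<1/2$.

\begin{lem}[Linear estimates]\label{linear}
{\rm(1)} For $t_0\in I$ and $\lambda\ge1$,
\[
\|f\|_X\sim\|f(t_0)\|_{L^2}+\|Lf\|_Y,\qquad
\|1_If\|_{X^b}+\lambda^{1/2}\|Q_{\ge\lambda}(1_If)\|_{L^2}\les\|f\|_X.
\]
In particular, $\|\sum_J\Box_Jf\|_X^2\sim\sum_J\|\Box_Jf\|_X^2$ for disjoint sets $J$.

{\rm(2)} On $I\times\R$,
\[
\|f\|_{L^4_tL^\infty_x}+\|f\|_{L^6}+|I|^{-1/8}\|f\|_{L^4}+\||D|^{1/2}f\|_{L^\infty_xL^2_t}\les\|f\|_X.
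\]

{\rm(3)} We have $X^{2/5}\subset L^4(\R^2)$. Each of $L^2_{t,x}$, $L^{4/3}_{t,x}$ and $L_t^{1/(1-\e)}L^2_x$ embeds in $Y$.
\end{lem}

\begin{proof}
By the usual Duhamel estimate \cite[Section 2.6]{Tao}, $f$ has an extension $\tilde f$ with $\|\tilde f\|_{X^{1-b}}\les\|f(t_0)\|_{L^2}+\|Lf\|_Y$. Since $1-b>1/2$, the function $F=1_IW(-t)\tilde f$ is bounded in $L^2_x$, and $\|F(\cdot+\delta)-F\|_{L^2}\les|\delta|^{1/2}\|\tilde f\|_{X^{1-b}}$. This gives (1). Part (2) follows by transference from the Strichartz estimates, including $L^8_tL^4_x$, and the local smoothing estimate. For (3), interpolate $X^0=L^2$ with $X^{1/2+\e}\subset L^6$, note that $X^b\subset L^{1/\e}_tL^2_x$, and take duals.
\end{proof}

Theorem \ref{th1} reduces to two propositions about smooth solutions.

\begin{prop}\label{prop:lin}
Let $\e$ be smaller than a suitable absolute constant. Let $u$ be a smooth solution with $\|u\|_{L^\infty([0,1];H^s)}\le A$, and let $w$ be a smooth solution of $Lw+3\partial_x(u^2w)=0$. Then
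\[
\|w\|_{L^\infty([0,1];L^2)}\les_A\|w(0)\|_{H^{1/4}}.
\]
\end{prop}

\begin{prop}\label{prop:apriori}
Let $u$ be a smooth solution with $\|u_0\|_{H^s}\le A$, and let $T\ge1$. For $0\le t\le T$ and all $N$,
\[
\|u(t)\|_{H^s}\les_AT^{5\e},\qquad
\|P_{>N}u(t)\|_{H^s}\les_{A,T}\|\Box_{\{|\xi|\ge N\}}u_0\|_{H^s}+N^{-1/8}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th1}]
By the symmetry $u(t,x)\mapsto u(-t,-x)$, it suffices to consider $t\geq0$. Given smooth $u_0,v_0$, let $u_\theta$ be the solution with data $(1-\theta)u_0+\theta v_0$, $0\le\theta\le1$. Proposition \ref{prop:apriori} bounds $u_\theta$ in $L^\infty([0,T];H^s)$. Classical energy estimates show that $w=\partial_\theta u_\theta$ exists and is a smooth solution of the linearized equation. We rescale $[0,T]$ to $[0,1]$, apply Proposition \ref{prop:lin} and integrate in $\theta$. This proves \eqref{mainest} for smooth data.

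If a sequence of smooth data is Cauchy in $H^s$, the solutions are therefore Cauchy in $C([0,T];L^2)$. Their high frequency tails are uniformly small in $H^s$ by Proposition \ref{prop:apriori}, so they are Cauchy in $C([0,T];H^s)$. Hence the solution map has a unique continuous extension. The bounds \eqref{mainest} pass to the limit, and so does the equation, since $H^s\subset L^6$.
\end{proof}

\section{Multilinear Strichartz estimates}

For $R\ges1$, let $B_R$ be the bilinear multiplier whose symbol is the indicator function of $\big||\xi_1|-|\xi_2|\big|\ge R$. The first estimate is classical.

\begin{lem}[Bilinear estimate]\label{bilinear}
$\|B_R(f,g)\|_{L^2}\les R^{-1/2+10\e}\|f\|_{X^b}\|g\|_{X^b}$.
\end{lem}

\begin{proof}
The derivative of $\xi_1\mapsto\omega(\xi_1)+\omega(\xi-\xi_1)$ is $2(|\xi_1|-|\xi-\xi_1|)$. It is monotone, and has size at least $2R$ on the support of the symbol. A change of variables and the Cauchy--Schwarz inequality give the constant $R^{-1/2}$ for free waves, and hence on $X^{1/2+\e}\times X^{1/2+\e}$. On $X^{2/5}\times X^{2/5}$ the constant is $O(1)$, by Lemma \ref{linear}(3) applied to $\mathcal F^{-1}|\widehat f|$ and $\mathcal F^{-1}|\widehat g|$. Now interpolate.
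\end{proof}

Let $\Sigma=\{\xi_1+\dots+\xi_4=0,\ \tau_1+\dots+\tau_4=0\}$. On $\Sigma$, denote by $\mu_1\ge\dots\ge\mu_4$ the numbers $|\xi_j|$ in decreasing order, and put $d=\mu_1-\mu_4$. If $d<\mu_1/2$, then exactly two of the $\xi_j$ are positive. Define
\[
\Lambda(m;f_1,\dots,f_4)=\int_\Sigma|m(\xi_1,\dots,\xi_4)|\prod_{j=1}^4|\widehat{f_j}(\tau_j,\xi_j)|.
\]
When we work on an interval $I$, the arguments of $\Lambda$ are understood to be multiplied by $1_I$.

\begin{cor}\label{quad}
If $\|f_j\|_{X^b}\le1$ for all $j$, then
\[
{\rm(a)}\ \Lambda(1)\les1,\qquad
{\rm(b)}\ \Lambda(1_{d\ge R})\les R^{-1/2+10\e},\qquad
{\rm(c)}\ \Lambda(1_{\mu_1\ge R,\ \mu_4\le\mu_1/10})\les R^{-1+20\e}.
\]
\end{cor}

\begin{proof}
We may assume $\widehat{f_j}\ge0$ and restrict to the region $|\xi_j|=\mu_j$. For (a), put every factor in $L^4$. For (b), apply Lemma \ref{bilinear} to $f_1,f_4$ and put $f_2,f_3$ in $L^4$. In (c), the triangle inequality gives $\mu_2\ge0.45\mu_1$. If $\xi_2,\xi_3$ have the same sign, then $2\mu_3\le\mu_1+\mu_4$. Otherwise one of them has the sign of $\xi_1$, so $\mu_1+\mu_3\le\mu_2+\mu_4$. In both cases $\mu_3\le0.55\mu_1$. Thus Lemma \ref{bilinear} applies to both pairs $f_1,f_3$ and $f_2,f_4$.
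\end{proof}

The next lemma is our form of the box decoupling in \cite{CGH}. Since we cannot afford any strong interaction between adjacent boxes, we place the endpoints where the function is small.

\begin{lem}[Decoupling into boxes]\label{box}
Let $N\gg1$, and let $a\in X$ have spectrum in $[N/64,64N]$. There is a partition of $\R$ into intervals $J$ of length $N^{1/2}$ with the following property. If $f$ has spectrum in $[N/64,64N]$, and $\cN(a,f)$ is either $|a|^2f$ or $a^2\bar f$, then
\[
\Big(\sum_J\|\Box_J\cN(a,f)-\cN(\Box_Ja,\Box_Jf)\|_Y^2\Big)^{1/2}\les N^{-1/10}\|a\|_X^2\|f\|_X.
\]
\end{lem}

\begin{proof}
Let $R=N^{1/4}$, and let $Z$ be the $R$-neighbourhood of $\theta+N^{1/2}\Z$. Averaging $\|\Box_Z1_Ia\|_{X^b}^2$ over $\theta\in[0,N^{1/2}]$, we find $\theta$ such that
\begin{equation}\label{buffer}
\|\Box_Z1_Ia\|_{X^b}\les N^{-1/8}\|a\|_X.
\end{equation}
We take $\theta+N^{1/2}\Z$ as the set of endpoints.

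Pair the $J$th term with $\phi_J$, where $\sum\|\phi_J\|_{X^b}^2\le1$. We may assume that $\phi_J$ has spectrum in the concentric interval $3J$. These intervals have bounded overlap, so $\widehat\phi=\sum|\widehat{\phi_J}|$ satisfies $\|\phi\|_{X^b}\les1$. Interactions in which the three input frequencies and the output frequency lie in one box cancel. Hence the sum of the pairings is bounded by $\Lambda$, applied to $a,a,f,\phi$ or their conjugates, over the remaining interactions.

The part with $d\ge R$ is acceptable by Corollary \ref{quad}(b). If $d<R$, the input and output frequencies are all positive and lie in an interval of length less than $R$. This interval contains an endpoint, so all of them belong to $Z$. We conclude by Corollary \ref{quad}(a) and \eqref{buffer}.
\end{proof}

\section{Proof of Theorem \ref{th2}}

Until the end of the proof of Theorem \ref{th2}, implicit constants are absolute, except in the notation $O_q$ and $O_{q,h}$.

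Let $e_{jk}$ be the $2\times2$ matrix units. Put $\sigma=e_{11}-e_{22}$, $\sQ=qe_{12}+\bar qe_{21}$ and $\sH=he_{12}+\bar he_{21}$. Equation \eqref{nls} is the compatibility condition $\sU_t-\sV_x+\sU\sV-\sV\sU=0$ for the system
\begin{equation}\label{lax}
\psi_x=\sU\psi,\quad\psi_t=\sV\psi,\qquad \sU=-iz\sigma+\sQ,\quad \sV=2z\sU+i\sigma(\sQ_x-\sQ^2).
\end{equation}
Write $z=\xi+i\eta$, $p=(t,x)$ and $\theta(p)=zx+2z^2t$. We use the following standard facts about Jost solutions for Schwartz potentials in the defocusing case \cite[Part One, Chapter I]{FT}. For $\eta\ge0$ there are solutions $\psi^\pm$ of \eqref{lax} with
\[
e^{i\theta}\psi^-\to(1,0)^\top\quad(x\to-\infty),\qquad e^{-i\theta}\psi^+\to(0,1)^\top\quad(x\to+\infty).
\]
They are continuous in $\eta\ge0$ and holomorphic in $\eta>0$. The functions $e^{\mp i\theta}\psi^\pm$ differ from these limits by $O_q(\langle z\rangle^{-1})$, uniformly on $[0,1]\times\R$. The Wronskian $\alpha(z)=\det(\psi^-,\psi^+)$ is independent of $p$ and has no zeros in $\eta\ge0$.

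We first record bounds that depend only on the mass. Let
\[
m_-=\psi_2^-/\psi_1^-,\qquad m_+=\psi_1^+/\psi_2^+,\qquad\gamma=1+M/\eta.
\]

\begin{lem}\label{weyl}
For $\eta>0$ we have $|m_\pm|\le1$, and
\begin{align}
|\psi^+(p)||\psi^-(p)|&\les\gamma|\alpha|,\label{w1}\\
|m_\pm(t,x)|&\le2\int_0^\infty e^{-2\eta r}|q(t,x\pm r)|\,dr,\label{w2}\\
\big|\log|\psi_2^+(p)|-\re(i\theta(p))\big|&\le M/\eta.\label{w3}
\end{align}
\end{lem}

\begin{proof}
Nonzero solutions of \eqref{lax} satisfy $\partial_x(|\psi_1|^2-|\psi_2|^2)=2\eta|\psi|^2$ and $|\partial_x\log|\psi||\le\eta+|q|$. The first relation, which relies on the defocusing sign, gives $|m_\pm|\le1$. By the second, $|\psi|$ changes by a bounded factor on intervals of length $(\eta+M)^{-1}$. Hence
\[
|\psi_1^-|^2-|\psi_2^-|^2=2\eta\int_{-\infty}^x|\psi^-|^2\ges\gamma^{-1}|\psi^-|^2.
\]
Since $|\alpha|\ge(|\psi_1^-|-|\psi_2^-|)|\psi_2^+|$, we obtain \eqref{w1}. The bound \eqref{w2} follows by integrating
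\[
\partial_xm_-=2izm_-+\bar q-qm_-^2,\qquad \partial_xm_+=-2izm_++q-\bar qm_+^2
\]
from $-\infty$ and $+\infty$ respectively. It implies $\|m_+\|_{L^2_x}\le M^{1/2}/\eta$. Then \eqref{w3} follows from $\partial_x\log\psi_2^+=iz+\bar qm_+$.
\end{proof}

Let $\sT=\sT(p,p';z)$ be the transfer matrix, so that $\psi(p)=\sT\psi(p')$ for solutions of \eqref{lax}. It is entire in $z$ and has determinant one. For a matrix $Z$, put
\[
Z^\star=(e_{12}+e_{21})\bar Z(e_{12}+e_{21}),\qquad [Z]=Z-Z^\star.
\]
Then $\sH^\star=\sH$ and $\sT(z)^\star=\sT(\bar z)$.

Let $\Pi_\pm(p)$ be the projection onto $\psi^\pm(p)$ along $\psi^\mp(p)$, so that $\sT\Pi_\pm(p')=\Pi_\pm(p)\sT$. Abbreviate $\Pi_\pm=\Pi_\pm(p')$. For off-diagonal $Z$, define $\cA Z$, $\cB Z$, $\cD Z$ and $\cE Z$ as the off-diagonal parts of
\[
\sT\Pi_+Z\Pi_-\sT^{-1},\quad \sT\Pi_-Z\Pi_+\sT^{-1},\quad \operatorname{tr}(\Pi_+Z)\big(\Pi_+(p)-\Pi_-(p)\big),\quad \sT Z\sT^{-1},
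\]
respectively. Since $\Pi_\pm Z\Pi_\pm=\pm\operatorname{tr}(\Pi_+Z)\Pi_\pm$, we have $\cE=\cA+\cB+\cD$. Explicitly,
\begin{equation}\label{proj}
\sT\Pi_+=\alpha^{-1}\psi^+(p)\det(\psi^-(p'),\cdot\,),\qquad
\sT\Pi_-=\alpha^{-1}\psi^-(p)\det(\,\cdot\,,\psi^+(p')),
\end{equation}
and $\Pi_\pm\sT^{-1}$ are obtained by exchanging $p$ and $p'$. With $\vartheta=\theta(p)-\theta(p')$, it follows that for $\eta\geq0$
\begin{equation}\label{asym}
\begin{gathered}
\cA Z=e^{2i\vartheta}\big(Z_{21}e_{21}+O_q(|Z|/\langle z\rangle)\big),\qquad
\cB Z=e^{-2i\vartheta}\big(Z_{12}e_{12}+O_q(|Z|/\langle z\rangle)\big),\\
\cD Z=O_q(|Z|/\langle z\rangle^{2}).
\end{gathered}
\end{equation}
For real $z$ and $Z=Z^\star$ we have $[\cE Z]=0$, that is,
\begin{equation}\label{switch}
[\cA Z]=-[\cB Z+\cD Z].
\end{equation}

\begin{lem}[The kernel]\label{kernel}
Let $h(0)\in C_c^\infty$, $p=(t,x)$ with $0<t\le1$, and $p'=(0,y)$. Then
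\[
-\pi\sigma\sH(p)=\int_\R\mathcal K(p,p')\sH(p')\,dy,
\]
where $\mathcal K$ is real-linear and continuous in $y$. For $Z=Z^\star$ and any $z_0$ with $\im z_0\ge0$,
\begin{equation}\label{K}
\mathcal KZ=\Big[\int_{\re z_0}^{z_0}\cE Z\,dz+\int_{z_0}^{iM+\infty}\cA Z\,dz+\int_{z_0}^{iM-\infty}\cB Z\,dz+\int_{z_0}^{z_0+i\infty}\cD Z\,dz\Big].
\end{equation}
The paths lie in $\eta\ge0$, and the middle two eventually follow the line $\eta=M$.
\end{lem}

\begin{proof}
Let $z$ be real, let $\Psi(p')=\sT(p',p)$, and let $\dot\sV$ be the variation of $\sV$ in the direction $h$. The linearized compatibility condition reads $\partial_t(\Psi^{-1}\sH\Psi)=\partial_x(\Psi^{-1}\dot\sV\Psi)$. Since $\Psi$ is bounded, the spatial integral of $\Psi^{-1}\sH\Psi$ is conserved. Multiplying by $\Pi_+(p)$ on the left and $\Pi_-(p)$ on the right, we see that
\[
F(z)=\int_\R\cA(p,(t',y);z)\sH(t',y)\,dy
\]
does not depend on $t'$.

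Take first $t'=t$. By \eqref{switch}, $[F]=[G]$ on the real axis, where
\[
G(z)=\int_{y<x}\cA\sH\,dy-\int_{y>x}(\cB+\cD)\sH\,dy.
\]
By \eqref{asym}, $G$ is holomorphic in $\eta>0$ and continuous in $\eta\geq0$. Integrating the leading terms by parts, we get for $|z|\geq1$
\[
G(z)=-\frac i{2z}\sigma\sH(p)+O_{q,h}\Big(\frac1{|z|(1+\eta)}\Big).
\]
Closing the contour by a large semicircle gives $\int_{-R}^RG\,dz\to-\frac\pi2\sigma\sH(p)$. As $(\sigma\sH)^\star=-\sigma\sH$, we arrive at the closure relation
\[
\lim_{R\to\infty}\int_{-R}^R[F]\,dz=-\pi\sigma\sH(p).
\]

Now take $t'=0$. By \eqref{switch} and Cauchy's theorem,
\[
\int_{-R}^R[\cA Z]\,dz=\Big[\int_{\re z_0}^{z_0}\cE Z\,dz+\int_{z_0}^R\cA Z\,dz+\int_{z_0}^{-R}(\cB+\cD)Z\,dz\Big].
\]
Here $|e^{2i\vartheta}|=e^{-2\eta(x-y)-8t\xi\eta}$. By \eqref{asym}, the integrals of $\cA$ over $[R,R+iM]$ and of $\cB$ over $[-R,-R+iM]$ tend to zero. So do the integrals of $\cD$ over large arcs. Thus the expression converges to \eqref{K}, locally uniformly in $y$, and the lemma follows.
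\end{proof}

Up to the constant factor $-\pi\sigma$, $\mathcal K$ is the integral kernel of the flow of \eqref{lnls}. It is therefore covariant under translations, Galilean boosts and the scaling $q\mapsto\lambda q(\lambda^2t,\lambda x)$. The choice $\lambda=t^{1/2}\le1$ does not increase the mass. So the first estimate in Theorem \ref{th2} reduces to
\begin{equation}\label{goal}
\|\mathcal K(p,p')\|\le M^C\qquad\text{for }p=(1,0),\ p'=(0,0).
\end{equation}
Fix these two points. The function $\ell(z)=\log|\psi_2^+(p)/\psi_2^+(p')|$ is harmonic in $\eta>0$. Lemma \ref{weyl} and \eqref{proj} give
\begin{gather}
|\ell+4\xi\eta|\le2M/\eta,\label{ell}\\
\|\cA\|\les\gamma^2e^{2\ell},\qquad\|\cB\|\les\gamma^2e^{-2\ell},\qquad\|\sT\|\les\gamma e^{|\ell|}.\label{ABT}
\end{gather}
The factors $e^{\pm\ell}$ may be exponentially large in $M$. We avoid them by following the zero set of $\ell$.

\begin{lem}[Choice of contour]\label{contour}
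There are points $z_0,z_1$ with $M^{-4}\le\im z_0\le1$, $\im z_1=M$ and $|\re z_1|\le1/M$ such that:

{\rm(1)} $\|\sT\|\le M^C$ on the segment $[\re z_0,z_0]$;

{\rm(2)} $z_0$ and $z_1$ are joined by a path of length at most $M^C$ on which $\eta\ge M^{-4}/2$ and $|\ell|\le1$.
\end{lem}

\begin{proof}
The function $v=\log\|\sT\|$ is nonnegative, continuous and subharmonic on $\C$, and $v(\bar z)=v(z)$. We claim that
\begin{equation}\label{growth}
v(z)\les M+|z|^2\qquad\text{on }\C.
\end{equation}
By \eqref{ell} and \eqref{ABT}, $v\les(M+|z|^2)(1+1/|\eta|)$. We remove the last factor by the mean value argument of \cite[Section 9]{FS}. Let $\mathbb D$ be the unit disc centred at $\zeta$, and let $S=\sup_{\mathbb D}(1-|z-\zeta|)^4v(z)$. For $z\in\mathbb D$, we have $v\le Sr^{-4}$ on the disc of radius $r=(1-|z-\zeta|)/2$ about $z$. The mean value inequality gives $v(z)\les r^{-4}S^{1/2}\int_{\mathbb D}v^{1/2}$. Hence $v(\zeta)\le S\les(\int_{\mathbb D}v^{1/2})^2$. Since $|\eta|^{-1/2}$ is locally integrable, \eqref{growth} follows.

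Consider the rectangle $|\xi|\le M^9$, $M^{-4}\le\eta\le M$. By \eqref{ell}, $\ell>0$ on its left side and $\ell<0$ on its right side. The zero set of $\ell$ in the rectangle is a finite union of analytic arcs and points, and it separates these two sides. So it contains a simple arc $\Gamma$ from a point $z_2$ on the bottom to a point $z_1$ on the top. On $\Gamma$, \eqref{ell} gives $|\xi|\eta^2\le M/2$, and in particular $|\re z_1|\le1/M$. By \eqref{ABT}, for a suitable absolute $C\geq1$,
\[
\tilde v:=v-\log(CM^5)\le0\qquad\text{on }\Gamma\text{ and on its reflection }\bar\Gamma.
\]
For (1), it suffices to find $z_0\in\Gamma$ with $\im z_0\le1$ and $\tilde v\le C$ on $[\re z_0,z_0]$.

{\bf Case 1:} $|\re z_2|\le3M$. Take $z_0=z_2$. We use Beurling's estimate \cite[Section III.9]{GM} in the following form. If a subharmonic function is at most $\beta\geq0$ on a closed unit disc with centre $z_0$, and is nonpositive on an arc from $z_0$ to the boundary, then it is at most $C\beta|z-z_0|^{1/2}$ in the disc. Here $\beta\les M^2$ by \eqref{growth}, and $|z-z_0|\le M^{-4}$ on the segment. Thus $\tilde v\le C$ there.

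{\bf Case 2:} $|\re z_2|>3M$, say $\re z_2>3M$. Then $\Gamma$ has a subarc $\Gamma'$ which crosses the strip $M\le\xi\le3M$ and meets its edges only at the endpoints. On $\Gamma'$ we have $\eta\le1$. The arcs $\Gamma'$, $\bar\Gamma'$ and two vertical segments bound a Jordan domain $\Omega\subset\{|\eta|\le1\}$, which contains the point $2M$. By \eqref{growth} and the maximum principle,
\[
\tilde v\le CM^2\,\frac{\cosh(\xi-2M)\cos\eta}{\cosh M}\qquad\text{on the closure of }\Omega.
\]
Let $z_0$ be the lowest point of $\Gamma'$ on the line $\xi=2M$. The segment $[2M,z_0]$ lies in the closure of $\Omega$, so $\tilde v\le C$ on it.

It remains to prove (2). By \eqref{ell} and interior estimates for harmonic functions, $|\nabla\ell|\le M^C$ within distance $M^{-4}/4$ of the rectangle. Take the closed squares of a grid of mesh $M^{-C'}$ that meet $\Gamma$, with $C'$ a large absolute constant. Their union is connected, and $|\ell|\le1$ on it. Their number is bounded by a fixed power of $M$. A chain of distinct squares from $z_0$ to $z_1$ contains the required path.
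\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We estimate the terms of \eqref{K} with $z_0$ from Lemma \ref{contour}.

$\bullet$ Since $\|\cE\|\les\|\sT\|^2$, the first term is at most $M^C$.

$\bullet$ For $\cA$ and $\cB$, we follow the path of Lemma \ref{contour}(2) to $z_1$ and then the line $\eta=M$. The path contributes at most $M^C$ by \eqref{ABT}. On the line, $\gamma=2$ and $|\ell+4M\xi|\le2$, so each half-line contributes $O(1)$.

$\bullet$ By \eqref{w1}, the off-diagonal entries of $\Pi_\pm$ are $O(\gamma m)$, where $m=|m_+|+|m_-|$. Thus $\|\cD\|\les\gamma^2m(p)m(p')$. The Laplace transform is bounded on $L^2(0,\infty)$, so \eqref{w2} gives $\int_0^\infty m^2\,d\eta\les M$ on every vertical line. The last term is therefore at most $M^C$.

This proves \eqref{goal}, and by density the first estimate of the theorem.

For the second estimate, let $h_0=e^{it\partial_x^2}h(0)$. Then $h-h_0$ solves \eqref{lnls} with zero data and a source of size $O(|q|^2|h_0|)$. Duhamel's formula and the first estimate give
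\[
\|(h-h_0)(t)\|_{L^\infty}\le M^C\int_0^t(t-t')^{-1/2}\|h_0(t')\|_{L^\infty}\,dt'\le M^C\|h_0\|_{L^4_tL^\infty_x}.
\]
Hence $\|h\|_{L^4([0,1];L^\infty)}\le M^C\|h(0)\|_{L^2}$. We conclude by integrating $\frac d{dt}\|h\|_{L^2}^2\le4M\|h\|_{L^\infty}^2$.
\end{proof}

We shall apply the theorem to approximate solutions.

\begin{cor}\label{stab}
There is an absolute constant $C_*$ such that the following holds for $M\ge M_0(\e)$ and $I=[0,T]\subset[0,1]$. Suppose that $q,h\in X$ and $F,G\in Y$ have positive spectrum, and that
\[
Lq=-2i|q|^2q+F,\qquad Lh=-2i(2|q|^2h+q^2\bar h)+G.
\]
If $\|q\|_X^2\le M$ and $\|F\|_Y\le M^{-C_*}$, then $\|h\|_X\le M^{C_*}(\|h(0)\|_{L^2}+\|G\|_Y)$.
\end{cor}

\begin{proof}
In this proof, define $L$, $X$ and $Y$ with $\xi^2$ in place of $\omega(\xi)$. This changes neither the statement nor Lemma \ref{linear}. Constants depending on $\e$ are absorbed into one power of $M$.

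Take a Schwartz solution $\tilde q$ of \eqref{nls} with mass at most $M$ and $\|\tilde q(0)-q(0)\|_{L^2}\le M^{-C_*}$. The local $L^2$ theory \cite[Section 3.3]{Tao}, iterated on intervals of length $\sim M^{-2}$, bounds $\tilde q$ by $M^C$ in $L^4_tL^\infty_x\cap L^6$. We claim that, on every interval $[0,t]\subset I$,
\begin{equation}\label{inh}
\|f\|_X\le M^C\big(\|f(0)\|_{L^2}+\|\tilde G\|_Y\big)\quad\text{if}\quad Lf=-2i(2|\tilde q|^2f+\tilde q^2\bar f)+\tilde G.
\end{equation}
Indeed, let $Lf_1=\tilde G$ with $f_1(0)=f(0)$. Then $f-f_1$ solves the linearized equation with a source $O(|\tilde q|^2|f_1|)$, which is controlled in $L^2_{t,x}$ by the $L^6$ norms. Theorem \ref{th2} and Duhamel's formula bound $f$ in $L^\infty_tL^2_x$. Then \eqref{inh} follows from $\|\tilde q^2f\|_{L^2}\le\|\tilde q\|_{L^4_tL^\infty_x}^2\|f\|_{L^\infty_tL^2_x}$.

Applied to $q-\tilde q$, \eqref{inh} shows that $\delta(t)=\|q-\tilde q\|_{L^6([0,t]\times\R)}$ satisfies
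\[
\delta\le M^C(M^{-C_*}+\delta^2+\delta^3),
\]
with $C$ independent of $C_*$. For large $C_*$, continuity gives $\delta(T)\le2M^{C-C_*}$. So $h$ solves the equation linearized at $\tilde q$, with an extra source whose $L^2$ norm is at most $M^{C'-C_*}\|h\|_X$. For large $C_*$ this term is absorbed in \eqref{inh}.
\end{proof}

\section{The gauge transform}

Put $\rho=10^{-3}$. In Lemmas \ref{flux}--\ref{rem}, $u$ is a smooth solution on an interval $I$ with $|I|\le1$, and
\begin{equation}\label{H}
\|u\|_{L^\infty_IH^s}+\sup_NN^{1/2-\rho}\|P_Nu\|_{X(I)}\le B.
\end{equation}
Implicit constants may depend on $B$. Thus $\|u\|_X+\|u\|_{L^\infty_tL^6_x}\les1$ and $\|\Box_{\{|\xi|\ge R\}}u\|_X\les R^{-1/2+\rho}$.

\begin{lem}\label{flux}
For $K\ge1$, let $\Phi_K=\partial_xP_{\le K}u\cdot\big(P_{\le K}(u^3)-(P_{\le K}u)^3\big)$. Then $\|\Phi_K\|_{L^1(I\times\R)}\les K^{-1/3}$.
\end{lem}

\begin{proof}
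Decompose the differentiated factor into frequencies $N_1\le4K$, and the others into frequencies $N_2\ge N_3\ge N_4$. The difference vanishes unless $N_2>K/6$. In the remaining terms we regard $P_{\le K}$ as an integrable superposition of translations.

If $\min(N_1,N_4)\le N_2/8$, we apply Lemma \ref{bilinear} to that factor and the factor of frequency $N_2$, and put the other two in $L^4$. This gives $N_1N_2^{-1/2+10\e}\prod N_j^{-1/2+\rho}$, which sums to $O(K^{-1/2+2\rho+10\e})$. Otherwise all $N_j\sim K$, and the $L^4$ estimate gives $O(K^{-1+4\rho})$.
\end{proof}

For $N$ large, put $K=N^{1/10}$ and $u_\lo=P_{\le K}u$, and define
\[
\Theta=\frac32\int_{-\infty}^xu_\lo^2\,dy,\qquad g=P_{\le N^{1/2}}e^{i\Theta},\qquad L_N=L+3u_\lo^2\partial_x.
\]

\begin{lem}\label{gauge}
If $f$ and $F$ have positive spectrum in $\{\xi\sim N\}$, then
\begin{gather}
\|L(gf)-gL_Nf\|_Y\les N^{-1/40}\|f\|_X,\label{g1}\\
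\|gF\|_Y\les N^{20\e}\|F\|_Y,\qquad \|gf\|_X+\|\bar gf\|_X+N^2\|(1-|g|^2)f\|_X\les N^{20\e}\|f\|_X.\label{g2}
\end{gather}
\end{lem}

\begin{proof}
The equation gives $\|\partial_tu_\lo\|_{L^2_x}\les K^2$. By Bernstein's inequality, $|\partial_x^ke^{i\Theta}|\les_kK^k$ and $|\partial_x^k\partial_te^{i\Theta}|\les_kK^{k+2}$. Hence $g-e^{i\Theta}$ and its derivatives $\partial_t$, $\partial_x$, $\partial_x^2$ are $O(N^{-10})$ in $L^\infty$. Since $gf$ has positive spectrum,
\begin{equation}\label{gid}
L(gf)-gL_Nf=e^{i\Theta}(i\Theta_t+\Theta_{xx}+i\Theta_x^2)f+O_{L^2}(N^{-1}\|f\|_X).
\end{equation}
Using the equation and integrating by parts, we find
\[
\Theta_t=-3\Xi-3u_\lo P_{\le K}(u^3)+\tfrac34u_\lo^4+3\int_{-\infty}^x\Phi_K\,dy,\qquad
\Xi=\int_{-\infty}^xu_\lo\,\partial_x|D|u_\lo\,dy.
\]
Consequently
\[
|\Theta_t|+|\Theta_{xx}|+\Theta_x^2\les|\Xi|+K^{3/2}|u_\lo|+\|\Phi_K(t)\|_{L^1_x}.
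\]
The function $\Xi$ is a bilinear expression in $u_\lo$ with symbol $\frac{\omega(\xi_1)+\omega(\xi_2)}{2(\xi_1+\xi_2)}=O(K)$. On frequencies $O(K)$, this operator maps $L^2\times L^2$ to $L^2$ with norm $O(K^{3/2})$. The inequality $\|v\|_{L^2_xL^\infty_t}\le\|v(t_0)\|_{L^2}+\|v_t\|_{L^1_tL^2_x}$ now bounds $|\Xi|+K^{3/2}|u_\lo|$ by $O(K^{7/2})$ in $L^2_xL^\infty_t$. By local smoothing, its product with $f$ is $O(K^{7/2}N^{-1/2}\|f\|_X)$ in $L^2$.

Interpolating Lemma \ref{flux} with the trivial bound $\|\Phi_K\|_{L^\infty_tL^1_x}\les K$ gives $\|\Phi_K\|_{L^{1/(1-\e)}_tL^1_x}\les K^{-1/4}$. Thus \eqref{g1} follows from Lemma \ref{linear}(3).

For \eqref{g2}, let $m$ be one of $g$, $\bar g$ and $N^2(1-|g|^2)$. It is bounded and has spectrum in $|\xi|\le4N^{1/2}$. We claim that
\begin{equation}\label{comm}
\|L(mf)-mLf\|_Y\les N^{20\e}\|f\|_X.
\end{equation}
For the third choice this is immediate from the bounds on $g-e^{i\Theta}$. For $g$ and $\bar g$, \eqref{gid} and its analogue for $-\Theta$ leave only the term $mu_\lo^2f_x$. We test it against $\phi$ with spectrum in $\{\xi\sim N\}$ and use Lemma \ref{bilinear} twice:
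\[
\|u_\lo f_x\|_{L^2}\|u_\lo\phi\|_{L^2}\les N^{20\e}\|f\|_X\|\phi\|_{X^b}.
\]
This proves \eqref{comm}. In particular, $\|mW(t)f_0\|_X\les N^{20\e}\|f_0\|_{L^2}$ for $f_0$ with spectrum in $\{\xi\sim N\}$.

Now let $\widehat\phi$ be supported in $\xi\sim N$, $|\tau+\omega(\xi)|\le\lambda$, where $\lambda\geq1$. Then
\[
\phi=\int_{-\lambda}^\lambda e^{it\tau}W(t)\phi_\tau\,d\tau,\qquad\int\|\phi_\tau\|_{L^2}\,d\tau\les\lambda^{1/2}\|\phi\|_{L^2}.
\]
We use Lemma \ref{linear}(1) if $\lambda'\ge4\lambda$, and the boundedness of $m$ otherwise, to get
\[
\|Q_{\ge\lambda'}(1_Im\phi)\|_{L^2}\les N^{20\e}\min\{1,(\lambda/\lambda')^{1/2}\}\|\phi\|_{L^2}.
\]
Since $0<b<1/2$, Schur's test over dyadic modulations shows that multiplication by $1_Im$ has norm $O(N^{20\e})$ in $X^b$, on functions with spectrum in $\{\xi\sim N\}$. Applying this to $\bar m$ and taking duals, we obtain $\|mF\|_Y\les N^{20\e}\|F\|_Y$. Together with \eqref{comm}, this proves \eqref{g2}.
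\end{proof}

Fix $\chi\in C_c^\infty((1/16,16))$ equal to one on $[1/8,8]$. Write $\chi_N=\chi(D/N)$ and $f^\flat=\Box_{[N/32,32N]}f$.

\begin{lem}\label{rem}
Let $w$ be a smooth solution of $Lw+3\partial_x(u^2w)=0$. Then
\begin{align*}
\big\|L_N\chi_Nu+3\partial_x\chi_N(|u^\flat|^2u^\flat)\big\|_Y&\les N^{-1/2-1/40},\\
\big\|L_N\chi_Nw+3\partial_x\chi_N\big(2|u^\flat|^2w^\flat+(u^\flat)^2\overline{w^\flat}\big)\big\|_Y&\les N^{-1/40}\|w\|_X.
\end{align*}
\end{lem}

\begin{proof}
Let $\nu(\xi)=\xi\chi(\xi/N)$. Let $\Delta$ be the set where two of $\xi_1,\xi_2,\xi_3$ lie in $[N/32,32N]$ and the third lies in $[-32N,-N/32]$. Let $\mathcal R$ be the trilinear multiplier with the symmetric symbol
\[
r=\nu(\xi_1+\xi_2+\xi_3)(1-1_\Delta)-\sum_{j=1}^3\nu(\xi_j)\prod_{k\le3,\,k\ne j}\varphi(\xi_k/K).
\]
The two expressions in the lemma equal
\[
-i\mathcal R(u,u,u)\qquad\text{and}\qquad-3i\mathcal R(u,u,w)-6u_\lo(P_{\le K}w)\partial_x\chi_Nu.
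\]
By Corollary \ref{quad}(c), the last term is $O_Y(N^{-1/2+\rho+20\e}\|w\|_X)$. We have $|r|\les N$, and on the support of $r$ some input frequency is $\ges N$. Placing this input last in $\mathcal R(u,u,u)$, we see that both estimates follow from
\[
\Lambda(r;u,u,f,\phi)\les N^{-1/30}\qquad\text{for }\|f\|_X,\|\phi\|_{X^b}\le1.
\]

{\bf Case 1:} $\mu_4>\mu_1/10$. The sum in $r$ vanishes, and all frequencies are $\sim N$. If $d\le N/100$, then $(\xi_1,\xi_2,\xi_3)\in\Delta$ and $r=0$. Thus Corollary \ref{quad}(b) gives the bound $N\cdot N^{-1/2+10\e}N^{-1+2\rho}$.

{\bf Case 2:} $\mu_4\le\mu_1/10$ and $\max(|\xi_1|,|\xi_2|)>K$. Corollary \ref{quad}(c) gives $N^{20\e}K^{-1/2+\rho}$.

{\bf Case 3:} $|\xi_1|,|\xi_2|\le K$. Here $r=\nu(\xi_1+\xi_2+\xi_3)-\nu(\xi_3)=O(K)$, and Corollary \ref{quad}(c) gives $KN^{-1+20\e}$.

Each of these bounds is at most $N^{-1/30}$.
\end{proof}

We can now derive \eqref{H}, with a loss proportional to $\e$, from the $H^s$ bound alone.

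\begin{lem}\label{Xbound}
Let $u$ be a smooth solution on $I_0$, with $|I_0|\le1$ and $\|u\|_{L^\infty_{I_0}H^s}\le A$. Then for all $N$ and all intervals $I\subset I_0$,
\[
\|P_Nu\|_{X(I)}\les_AN^{-1/2+450\e}.
\]
In particular, \eqref{H} holds with $B=B(A,\e)$.
\end{lem}

\begin{proof}
Assume $A\ge1$. Call $\delta>0$ \emph{admissible} if, for all $N$ and $I\subset I_0$,
\begin{equation}\label{boot}
\|P_Nu\|_{X(I)}\le3AN^{-1/2+50\e}\qquad\text{whenever }|I|\le\min(\delta,N^{-400\e}).
\end{equation}
We always have
\begin{equation}\label{crude}
\|P_Nu\|_{X(I)}\le2AN^{-s}+C|I|^{1/2}\|\partial_xP_N(u^3)\|_{L^\infty_tL^2_x}.
\end{equation}
Since $u$ is smooth, all sufficiently small $\delta$ are admissible.

Suppose that $\delta$ is admissible, and let $|I|\le\min(2\delta,N^{-400\e})$. By subdivision, and since $450\e\le\rho$, \eqref{H} holds on $I$ with $B=13A$. Also $\|u^\flat\|_{X(I)}\les N^{-1/2+50\e}$, so Lemma \ref{linear}(2) gives $\|u^\flat\|_{L^4(I\times\R)}\les N^{-1/2}$. For large $N$, Lemmas \ref{rem} and \ref{linear}(3) then give $\|L_N\chi_Nu\|_Y\les N^{-1/2}$. Write $\chi_Nu=\bar g(g\chi_Nu)+(1-|g|^2)\chi_Nu$. Since $u$ is real, Lemma \ref{gauge} yields
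\[
\|P_Nu\|_X\les\|\chi_Nu\|_X\les N^{20\e}\|g\chi_Nu\|_X\les N^{20\e}\big(N^{-s}+N^{-1/2+20\e}\big)\les N^{-1/2+40\e}.
\]
Thus the inequality in \eqref{boot} holds on $I$ for $N\ge N_0(A,\e)$. For $N<N_0$, the last term of \eqref{crude} is $O(\delta^{1/2}N_0A^3)$. So the inequality also holds for these $N$, provided $\delta\le\delta_0(A,\e)$.

Hence $2\delta$ is admissible whenever $\delta\le\delta_0$ is, and so $\delta_0$ is admissible. Summing \eqref{boot} over $O_A(N^{400\e})$ subintervals completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:lin}}

We work on $I=[0,T]\subset[0,1]$, with constants depending on $A$ and $\e$ but not on $T$. Let $N$ be large, and put
\[
a=gu^\flat,\qquad h=gw^\flat.
\]
These functions have spectrum in $[N/64,64N]$. By Lemmas \ref{Xbound} and \ref{gauge},
\begin{equation}\label{ah}
\|a\|_X\les N^{-1/2+470\e},\qquad\|h\|_X\les N^{20\e}\|w\|_X.
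\end{equation}

{\bf Step 1: The equations on a dyadic block.} Let $\Box=\Box_{[N/4,4N]}$. Since $g$ has spectrum in $|\xi|\le2N^{1/2}$, we have $\Box(g\chi_Nf)=\Box(gf)=\Box(gf^\flat)$ for every $f$. Lemmas \ref{gauge} and \ref{rem} therefore give
\[
L\Box a=-3\Box\big(g\,\partial_x(|u^\flat|^2u^\flat)\big)+O_Y(N^{-1/2-1/40+C\e}).
\]
Moreover,
\[
g\,\partial_x(|u^\flat|^2u^\flat)=\partial_x(|a|^2a)-g_x|u^\flat|^2u^\flat+\partial_x\big((1-|g|^2)g|u^\flat|^2u^\flat\big).
\]
The last two terms are $O(KN^{-3/2+C\e})$ in $L^{4/3}$. The same computation applies to $h$, with one factor $u^\flat$ replaced by $w^\flat$. Thus
\begin{equation}\label{block}
\begin{aligned}
L\Box a&=-3\partial_x\Box(|a|^2a)+O_Y(N^{-1/2-1/40+C\e}),\\
L\Box h&=-3\partial_x\Box(2|a|^2h+a^2\bar h)+O_Y(N^{-1/40+C\e}\|w\|_X).
\end{aligned}
\end{equation}

{\bf Step 2: The equations on a box.} Take the partition that Lemma \ref{box} associates with $a$, and keep the boxes $J\subset[N/4,4N]$. Let $\xi_J$ be the centre of $J$, and write $a_J=\Box_Ja$, $h_J=\Box_Jh$.

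Apply $\Box_J$ to \eqref{block}. The operator $(\partial_x-i\xi_J)\Box_J$ has symbol $O(N^{1/2})$, and $\|\cN(a,f)\|_Y\les\|a\|_X^2\|f\|_X$. Together with Lemma \ref{box} and \eqref{ah}, this gives, for $f=a$ or $f=h$,
\[
\Big(\sum_J\|\partial_x\Box_J\cN(a,f)-i\xi_J\cN(a_J,\Box_Jf)\|_Y^2\Big)^{1/2}\les N^{-1/10+C\e}\|f\|_X.
\]
Set $q_J=(3\xi_J/2)^{1/2}a_J$. We arrive at
\[
Lq_J=-2i|q_J|^2q_J+F_J,\qquad Lh_J=-2i(2|q_J|^2h_J+q_J^2\bar h_J)+G_J,
\]
where $F_J$ and $G_J$ have spectrum in $3J\subset(0,\infty)$, and
\[
\|q_J\|_X^2\les N^{940\e},\qquad \|F_J\|_Y\les N^{-1/40+C\e},\qquad
\Big(\sum_J\|G_J\|_Y^2\Big)^{1/2}\les N^{-1/40+C\e}\|w\|_X.
\]
Take $M=N^{1000\e}$. The constants $C$ and $C_*$ are absolute. So if $\e$ is small enough and $N\ge N_0(A,\e)$, the hypotheses of Corollary \ref{stab} hold for every $J$. We obtain
\[
\|h_J\|_X\le N^{1000C_*\e}\big(\|h_J(0)\|_{L^2}+\|G_J\|_Y\big).
\]

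{\bf Step 3: Summation.} The boxes cover $[N/3,3N]$. By orthogonality,
\[
\|\Box_{[N/3,3N]}h\|_X\les N^{C\e}\big(\|w^\flat(0)\|_{L^2}+N^{-1/40}\|w\|_X\big).
\]
We recover $w$ from the identity
\[
\Box_{[N/2,2N]}w=\Box_{[N/2,2N]}\big(\bar g\,\Box_{[N/3,3N]}h+(1-|g|^2)w^\flat\big).
\]
Since $w$ is real, \eqref{g2} gives
\[
\|P_Nw\|_X\les N^{-1/4+C\e}\|w(0)\|_{H^{1/4}}+N^{-1/40+C\e}\|w\|_X.
\]
Our last condition on $\e$ is $C\e\le1/80$. Summing over $N>N_0$, with $N_0=N_0(A,\e)$ large, we get
\[
\|P_{>N_0}w\|_X\le\|w(0)\|_{H^{1/4}}+\tfrac12\|w\|_X.
\]
For the low frequencies, Bernstein's inequality gives $\|\partial_xP_{\le N_0}(u^2w)\|_{L^2_x}\les N_0^{3/2}\|u\|_{L^4_x}^2\|w\|_{L^2_x}$. As $w$ is smooth, $\|w\|_X$ is finite, and so
\[
\|w(T)\|_{L^2}^2\le\|w\|_{X([0,T])}^2\les_A\|w(0)\|_{H^{1/4}}^2+\int_0^T\|w(t)\|_{L^2}^2\,dt.
\]
Gronwall's inequality finishes the proof of Proposition \ref{prop:lin}. \qed

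\section{Proof of Proposition \ref{prop:apriori}}

\begin{lem}[Almost conservation]\label{incr}
Under the assumptions of Lemma \ref{Xbound}, for $t,t'\in I_0$ and $N\ge2$,
\[
\big|\|P_Nu(t)\|_{L^2}^2-\|P_Nu(t')\|_{L^2}^2\big|\les_AN^{-5/4},\qquad
|E(P_{\le N}u(t))-E(P_{\le N}u(t'))|\les_AN^{-1/4}.
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{sym}
\Lambda(m;u,u,u,u)\les N^{-5/4}\qquad\text{if}\quad|m|\les1_{\mu_1\ges N}\min(d,\mu_3).
\end{equation}
Restrict to $\mu_1\sim N_1\ges N$, and note that $\mu_2\ge\mu_1/3$. Recall that \eqref{H} holds.

$\bullet$ If $\mu_4>\mu_1/10$, we decompose dyadically into $\langle d\rangle\sim R\les N_1$. Corollary \ref{quad}(a),(b) gives $\sum_RR^{1/2+10\e}N_1^{-2+4\rho}$.

$\bullet$ If $\mu_4\le\mu_1/10$, we decompose into $\langle\mu_3\rangle\sim R\les N_1$. Corollary \ref{quad}(c) gives $\sum_RR^{1/2+\rho}N_1^{-2+2\rho+20\e}$.

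Both sums are $O(N_1^{-5/4})$, which proves \eqref{sym}.

Next, if $\nu$ is odd and has Lipschitz constant one, then on $\Sigma$
\begin{equation}\label{odd}
|\nu(\xi_1)+\dots+\nu(\xi_4)|\les\min(d,\mu_3).
\end{equation}
Indeed, pairing the two largest frequencies gives the bound $4\mu_3$, which is at most $8d$ if $d\ge\mu_1/2$. If $d<\mu_1/2$, pairing frequencies of opposite signs gives the bound $2d$.

After symmetrization, $\frac d{dt}\|P_Nu\|_{L^2}^2=2\int u^3\,\partial_xP_N^2u$ has a symbol proportional to $\sum\nu(\xi_j)$, where $\nu$ is the symbol of $DP_N^2$. So \eqref{sym} and \eqref{odd} give the first estimate. For $v=P_{\le N}u$, the equation gives
\[
\frac d{dt}E(v)=\int\partial_x|D|v\,\big(P_{\le N}(u^3)-v^3\big)\,dx+3\int v^2\Phi_N\,dx.
\]
By Lemma \ref{flux} and $\|v\|_{L^\infty}\les N^\e$, the time integral of the second term is $O(N^{-1/3+2\e})$. The symmetrized symbol of the first term is proportional to
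\[
\sum_{j=1}^4\omega(\xi_j)\varphi(\xi_j/N)^2-\prod_{k=1}^4\varphi(\xi_k/N)\sum_{j=1}^4\omega(\xi_j).
\]
It vanishes for $\mu_1\le N$. It is $O(N\min(d,\mu_3))$ by \eqref{odd}, since only $|\xi_j|\le2N$ contributes. Thus \eqref{sym} gives the second estimate.
\end{proof}

Let $u$ be as in Proposition \ref{prop:apriori}. Put $S=2+\sup_{[0,T]}\|u(t)\|_{\dot H^s}$, which is finite, and choose a dyadic $\lambda\in[S^3,2S^3]$. By mass conservation, the rescaled solution \eqref{scaling} satisfies $\|u^\lambda(t)\|_{H^s}\le A+1$ on $[0,\lambda^2T]$. We apply Lemma \ref{incr} on $O(\lambda^2T)$ intervals and undo the scaling. For $N\ge2\lambda$ and $0\le t\le T$, this gives
\begin{equation}\label{long}
N\big|\|P_Nu(t)\|_{L^2}^2-\|P_Nu_0\|_{L^2}^2\big|+|E(P_{\le N}u(t))-E(P_{\le N}u_0)|\les_A\lambda^4TN^{-1/4}.
\end{equation}

Take a dyadic $N_*\sim(\lambda^4T)^4$ with $N_*\geq2\lambda$. Summing the first part of \eqref{long} over $N>N_*$, we get $\|P_{>N_*}u(t)\|_{H^s}\les_A1$. Since $E(P_{\le N_*}u_0)\les_AN_*^{2\e}$ and both terms of $E$ are nonnegative, the second part gives $\|P_{\le N_*}u(t)\|_{H^s}^2\les_AN_*^{2\e}$. Therefore
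\[
S^2\les_AN_*^{2\e}\les S^{96\e}T^{8\e},
\]
and so $S\les_AT^{5\e}$. This is the first assertion of Proposition \ref{prop:apriori}. It also bounds $\lambda$ in terms of $A$ and $T$. The second assertion then follows from the first when $N<\lambda$, and by summing \eqref{long} when $N\geq\lambda$. \qed

\end{document}
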